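# Quasiconformal models for hyperbolic groups and expanding coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyperbolic group is isomorphic to a discrete group of uniformly quasiconformal homeomorphisms of a round sphere. The limit set is a bi-Lipschitz copy of the boundary of the group, and the action on its complement is cocompact. The action extends to a uniformly bi-Lipschitz action on real hyperbolic space. This answers a question of M. Kapovich and shows, contrary to expectation, that an infinite discrete quasiconformal group can have property (T). On the other side of Sullivan's dictionary, we prove that every unramified topologically coarse expanding conformal system is conjugate to a uniformly quasiregular map on its repellor. Both results come from a uniformization theorem for manifold neighborhoods of Rips complexes of hyperbolic graphs.

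# 1. Introduction

Kleinian groups and rational maps have been generalized in two directions, which Haïssinsky and Pilgrim set side by side at the start of their memoir [HP].

In the first, the space is still a round sphere $\mathbb S^N$, and conformality is weakened to a uniform bound on dilatation. This gives the quasiconformal groups of Gehring and Martin [GM] and the uniformly quasiregular maps of Iwaniec and Martin [IM].

In the second, the space is an arbitrary compactum, and its geometry is produced by the dynamics. For groups one obtains the uniform convergence actions, which by Bowditch's theorem [Bo] are the actions of hyperbolic groups on their boundaries. For maps one obtains the topologically coarse expanding conformal (cxc) systems of [HP].

The second class is very large. Examples in the first have been built one at a time, and it is remarked in [HP] that the richness of uniformly quasiregular dynamics was unclear. We show that, for groups and for unramified maps, the first theory contains the whole of the second.

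**Theorem 1.1 (Realization of hyperbolic groups).** *Let $G$ be an infinite hyperbolic group. For every sufficiently large $N$, there is a faithful action of $G$ on $\mathbb S^N$ by orientation-preserving, uniformly quasiconformal homeomorphisms with the following properties.*

1. *There is an equivariant homeomorphism of $\partial G$ onto a compact set $\Lambda\subset\mathbb S^N$, which is bi-Lipschitz for a visual metric.*
2. *The action on $\mathbb S^N\setminus\Lambda$ is properly discontinuous and cocompact, and $\Lambda$ is the limit set.*
3. *The action extends to a properly discontinuous action on $\mathbb H^{N+1}$ by uniformly bi-Lipschitz homeomorphisms, whose orbit maps are quasi-isometric embeddings.*

There is no assumption on the torsion of $G$. Kapovich [K2] asked whether every hyperbolic group has a discrete uniformly quasiconformal action on some sphere. He expected a negative answer, with property (T) as the obstruction, as it is for Möbius groups. We may apply Theorem 1.1 to cocompact lattices in $\mathrm{Sp}(n,1)$, $n\ge2$, and to the nonlinear hyperbolic groups of [K1].

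**Corollary 1.2.** *There are infinite discrete uniformly quasiconformal groups with property (T), and there are finitely presented ones which are not linear. Every uniform convergence action on a perfect metrizable compactum is conjugate to the action of a discrete uniformly quasiconformal group on its limit set.*

The counterpart for maps is as follows.

**Theorem 1.3 (Realization of unramified cxc systems).** *Let $f:\mathfrak X_1\to\mathfrak X_0$ be a topologically cxc system with repellor $X$, and suppose that $f$ is a covering map, of degree $d$. For every sufficiently large $N$, there are open sets $\mathfrak Y_1\Subset\mathfrak Y_0\subset\mathbb S^N$ and a covering $g:\mathfrak Y_1\to\mathfrak Y_0$ of degree $d$ with the following properties.*

1. *There is a constant $K$ such that every iterate of $g$ is $K$-quasiregular on its domain.*
2. *The restriction of $g$ to its nonescaping set $\Lambda$ is conjugate to $f|X$. The conjugacy is bi-Lipschitz for a visual metric on $X$, so the spherical metric on $\Lambda$ belongs to the canonical gauge of $f$.*

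This applies, for instance, to all expanding maps of closed manifolds, including the anisotropic and Heisenberg examples of [HP, §4.5]. The dictionary gains a line:

| Group actions | Iterated maps |
|---|---|
| convex cocompact Kleinian group | hyperbolic rational map |
| uniform convergence group | unramified topologically cxc map |
| realized on the limit set of a quasiconformal group | realized on the repellor of a uniformly quasiregular map |

We do not estimate $N$ or the dilatation, and we do not treat cxc maps with branch points. The map in Theorem 1.3 is defined only near its repellor, as in the setting of [HP]. One should not expect $\Lambda$ to be the whole Julia set of a map of $\mathbb S^N$, since quasicircles already fail to be Julia sets in higher dimensions [Q].

The extra dimensions are essential. By theorems of Sullivan and Tukia [Su, T2], a quasiconformal group is conjugate to a Möbius group if $N=2$, or if it acts cocompactly on triples of points of $\mathbb S^N$, $N\ge3$. Quasiconformal groups which are not quasiconformally conjugate to Möbius groups were found by Tukia [T1]. Discrete ones were found by Martin [Mar] and by Freedman and Skora [FS], and Isachenko [Is] found some which are not even isomorphic to Möbius groups. The known Julia sets of uniformly quasiregular maps now include tori [KPW], wild Cantor sets [FW] and Cantor sets of spheres [FM]. All of these are special constructions.

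Two general results are close to Theorem 1.1. Bonk and Schramm [BS] embed every hyperbolic group quasi-isometrically in some $\mathbb H^n$, but the group does not act on the target. Farrell and Lafont [FL] make every torsion-free hyperbolic group act on a closed ball, but by homeomorphisms with no control of distortion. In the opposite direction, a recent preprint [O] constructs a hyperbolic group with no geometric action on any CAT(0) space.

The method can be summarized as follows.

> *We thicken the Rips complex of the hyperbolic graph attached to the dynamics into a manifold on which the dynamics acts by local isometries. We then forget the dynamics, and show that the boundary of any such thickening, after stabilization, is bi-Lipschitz to the complement of a compact set in a round sphere, with its quasihyperbolic metric.*

The second step is a version with bounded geometry of the stable uniqueness of thickenings, due for finite complexes to Mazur and Wall [Maz, W]. Topology with bounded geometry was developed by Attie [At]; we prove the little that we need. A priori there are two obstructions, a Whitehead torsion and a normal bundle, and contractibility alone does not dispose of them. Hyperbolicity does. For the first we combine Rips' contraction argument with a construction in the spirit of Dowker [D]. For the second we use the vanishing of $\ell^\infty$-cohomology in degrees at least two, known for hyperbolic groups from work of Gersten and Mineyev [Mi]. Rips-type models of expanding coverings were introduced by Nekrashevych [N].

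**Contents.** Section 2 contains the piecewise linear topology. Section 3 proves the uniformization theorem, which involves no dynamics. Section 4 constructs invariant thickenings and proves Theorems 1.1 and 1.3.

**Notation.** We put $I=[-1,1]$. We write $a\lesssim b$ if $a/b$ is bounded above by a constant depending only on the fixed data, and $a\asymp b$ if also $b\lesssim a$. A continuous map $g$ between open subsets of $\mathbb S^N$ is *$K$-quasiregular* if it belongs to $W^{1,N}_{\rm loc}$ and $\|Dg\|^N\le KJ_g$ almost everywhere. It is *$K$-quasiconformal* if it is also a homeomorphism. Contractible spaces are nonempty.

# 2. Piecewise linear topology with bounded geometry

Manifolds are piecewise linear (PL) and may have boundary. We use [RS1] for regular neighborhoods and [RS2] for block bundles. The classical theorems will be applied only to finite complexes of bounded size.

## 2.1. Uniform complexes

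A simplicial complex is *uniform* if the number of simplices containing a vertex is bounded. We give it the length metric in which all simplices are regular with unit edges.

A subdivision is *uniform* if the barycentric coordinates of its vertices take only finitely many values. A map between uniform complexes is *uniform* if it sends each simplex of some uniform subdivision affinely into a simplex, and the barycentric coordinates of the images of the vertices take only finitely many values. Uniform maps are Lipschitz.

**Finiteness principle.** Suppose that a PL construction is to be made on each member of a family of finite subcomplexes. Suppose that these subcomplexes, with the data given on them, fall into finitely many isomorphism types. We make the construction once for each type and copy it. The outcome is then uniform.

There are two ways to keep the copies from interfering. One may proceed by induction on the dimension of cells, the solution on the boundary of a cell being part of the data. Alternatively, if the members have bounded size and bounded overlap, one may color them with finitely many colors so that members of the same color are far apart, and treat one color at a time. We call this working *in rounds*. In both cases there are finitely many steps, and finitely many types occur at each step.

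For example, two uniform subdivisions have a common uniform subdivision. Products and compositions of uniform maps are uniform. The inverse of a uniform homeomorphism is uniform, so such a map is bi-Lipschitz. The images of finitely many uniform embeddings become full subcomplexes after a uniform subdivision of the target.

For subpolyhedra of a uniform complex, we write $M\approx M'$ if there is a uniform homeomorphism $M\to M'$ which moves points a bounded distance.

## 2.2. Regular neighborhoods

Let $P$ be a uniform manifold. We denote by $D(\tau,P)$ the cell dual to a simplex $\tau$. If $Z$ is a full subcomplex in the interior of $P$, its regular neighborhood is
$$\mathcal N(Z,P)=\bigcup_{v\text{ vertex of }Z}D(v,P).$$
Sending the barycenter of $\tau$ to the barycenter of $\tau\cap Z$ defines the *canonical retraction* $\mathcal N(Z,P)\to Z$. It is simplicial and uniformly homotopic to the identity.

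**Lemma 2.1.**

1. *Up to $\approx$, the manifold $\mathcal N(Z,P)$ is unchanged by a uniform subdivision of $P$.*
2. *Let $M$ be a uniform $m$-manifold. Let $B_i$ be $m$-balls of bounded size which are far apart, each meeting $M$ in an $(m-1)$-ball contained in $\partial B_i\cap\partial M$. Then $M\cup\bigcup B_i\approx M$.*
3. *Attaching an exterior collar gives $M\cup(\partial M\times[0,1])\approx M$.*

**Proof:** (1) Let $u$ be the simplicial function equal to $0$ at the vertices of $Z$ and to $1$ at the others. It takes finitely many values at the vertices of the subdivision. Choose $t>0$ smaller than all the positive ones. In either triangulation, move the barycenter of each simplex which crosses the level $u=t$ onto this level. This identifies both neighborhoods with $u^{-1}[0,t]$.

(2) Attaching a single ball along a face does not change a manifold, and the homeomorphism may be supported in any neighborhood of the ball [RS1, Chapter 3]. Apply the finiteness principle.

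(3) Attach the prisms $D\times[0,1]$ in rounds, where $D$ runs over the cells of $\partial M$ dual to vertices. Each prism meets the part already constructed in $(D\times0)\cup(D_0\times[0,1])$, where $D_0$ is a possibly empty submanifold of $\partial D$ of codimension zero. This is $D$ with a partial collar attached, hence a ball. So (2) applies. ∎

**Definition.** A uniform complex $Y$ is a *conical extension* of a full subcomplex $Z$ if the following holds: for every full subcomplex $Z_1\supset Z$ and every vertex $c\notin Z_1$, the complex $\operatorname{lk}(c,Y)\cap Z_1$ is contractible.

**Proposition 2.2 (Conical extensions do not change neighborhoods).** *Let $Y$ be a conical extension of $Z$.*

1. *There is a uniform deformation retraction of $Y$ onto $Z$.*
2. *Let $Y$ be uniformly embedded in the interior of a uniform manifold $P$ of dimension $m\ge\max\{7,\dim Y+3\}$. Subdivide $P$ so that all subcomplexes of $Y$ are full subcomplexes. Then $\mathcal N(Y,P)\approx\mathcal N(Z,P)$.*

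**Proof:** Add the vertices of $Y\setminus Z$ to $Z$ in rounds. Adding one vertex $c$ replaces a full subcomplex $Z_1$ by $Z_2=Z_1\cup(c*L)$, where $L=\operatorname{lk}(c,Y)\cap Z_1$ is contractible and has bounded size. The cone $c*L$ deformation retracts onto $L$, and (1) follows.

For (2), we use the following consequence of the h-cobordism theorem. In a manifold of dimension at least six, a regular neighborhood of a compact contractible polyhedron of codimension at least three is a ball. Indeed it is contractible, and its boundary is simply connected by general position.

Let $Z'$ be the full subcomplex of $P$ spanned by the vertices lying in $Z_2\setminus Z_1$. Then
$$\mathcal N(Z_2,P)=\mathcal N(Z_1,P)\cup B,\qquad B=\mathcal N(Z',P).$$
The complex $Z'$ is a deformation retract of the open cone $Z_2\setminus Z_1$. It is therefore contractible, and $B$ is an $m$-ball of bounded size.

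We claim that $B_0=B\cap\mathcal N(Z_1,P)$ is an $(m-1)$-ball. Map $P$ simplicially to a triangle $e_0e_1e_2$, sending the vertices of $Z_1$ to $e_0$, those of $Z'$ to $e_1$, and all others to $e_2$. Without changing the combinatorics, we may place the barycenters of $P$ over barycenters of faces of the triangle. Then $\partial\mathcal N(Z_1,P)$ is the preimage of the broken line joining the midpoint $e$ of $e_0e_1$, the center of the triangle, and the midpoint of $e_0e_2$. The set $B_0$ is the preimage of the first segment.

A simplicial map is a product over the interior of a simplex. Hence $B_0$ is PL homeomorphic to the preimage of a short initial part of this segment. That preimage is a regular neighborhood, in $\partial\mathcal N(Z_1,P)$, of the fiber over $e$. This fiber is the frontier of a regular neighborhood of $L$ in $c*L$, so it is homeomorphic to $L$. It is thus contractible and of codimension at least three, and the claim follows.

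Now apply Lemma 2.1(2) in each round. ∎

## 2.3. Normal bundles

**Definition.** A uniform complex is *boundedly acyclic* if it is contractible and every bounded real cocycle of degree at least two is the coboundary of a bounded cochain.

By simplicial approximation, uniform maps and homotopies induce chain maps and chain homotopies which are bounded in the $\ell^1$-norm. So this property is invariant under uniform homotopy equivalence. For the same reason, it may be tested on the cellular cochains of a decomposition into PL balls of bounded size.

**Lemma 2.3.** *On a boundedly acyclic complex, let $u$ be a cocycle of degree at least two which takes finitely many values in an abelian group. Then $u$ is the coboundary of a cochain taking finitely many values.*

**Proof:** The values generate a finite product of cyclic groups, and we treat each factor separately. For a finite factor, contractibility suffices. For the factor $\mathbb Z$, write $u=\delta b=\delta\beta$, where $b$ is integral and $\beta$ is real and bounded. Then $\beta-b$ is a cocycle of positive degree, so $\beta-b=\delta\gamma$. The cochain
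$$b+\delta\lfloor\gamma\rfloor=\beta-\delta(\gamma-\lfloor\gamma\rfloor)$$
is an integral bounded primitive of $u$. ∎

**Proposition 2.4 (Normal bundles are uniformly trivial).** *Let $M$ be a submanifold of codimension $q\ge3$ of a uniform manifold $P$, and suppose that $M$ is a full subcomplex. Let $Z$ be a boundedly acyclic full subcomplex lying in the interiors of both $M$ and $P$. Then there is a uniform homeomorphism*
$$\mathcal N(Z,M)\times I^q\to\mathcal N(Z,P)$$
*which is the inclusion on $\mathcal N(Z,M)\times0$.*

**Proof:** The base $\mathcal N(Z,M)$ is decomposed into the cells $D(\tau,M)$, where $\tau$ is a simplex of $M$ with a vertex in $Z$. It is boundedly acyclic, since it deformation retracts uniformly onto $Z$. The ball pairs $(D(\tau,P),D(\tau,M))$ are unknotted because $q\ge3$. They are the blocks of a block bundle over the base, with total space $\mathcal N(Z,P)$ [RS2, I, §4]. The restrictions of this bundle to closed cells fall into finitely many types.

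We follow the usual obstruction theory, keeping the number of types finite. The base is contractible, so the bundle can be oriented. Choose oriented trivializations over the vertices. Since $\pi_0(\widetilde{PL}_q)=\mathbb Z/2$, they extend over the edges. By the finiteness principle, this gives a uniform trivialization over the $1$-skeleton.

Suppose that a uniform trivialization is given over the $(i-1)$-skeleton, where $i\ge2$. The obstructions to extending it over the $i$-cells form a cocycle $u$ with values in the abelian group $\pi_{i-1}(\widetilde{PL}_q)$. The value of $u$ on an oriented cell depends only on the bundle over this cell and on the trivialization over its boundary. So $u$ takes finitely many values. By Lemma 2.3, $u=\delta b$, where $b$ also takes finitely many values.

Over each $(i-1)$-cell $e$, alter the trivialization, relative to $\partial e$, by an automorphism representing $-b(e)$. There are finitely many types of alteration, so the new trivialization can be taken uniform. Its obstruction cocycle vanishes. It therefore extends over each $i$-cell, and uniformly so by the finiteness principle. The induction stops at $i=\dim M$. ∎

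# 3. Geometrization

In this section $\Gamma$ is an infinite connected Gromov hyperbolic graph of bounded valence, with a base vertex $o$. We assume that it is *quasi-starlike*: every vertex lies within a bounded distance of a ray issuing from $o$. We write $|x|=d(o,x)$ for the *level* of $x$ and $(x|z)$ for the Gromov product at $o$. See [GH] for background.

The *Rips complex* $\Sigma=\Sigma_r(\Gamma)$ has as simplices the sets of vertices of diameter at most $r$. It is uniform. A *thickening* of $\Sigma$ is a manifold $W=\mathcal N(\Sigma,P)$, where $\Sigma$ is uniformly embedded as a full subcomplex in the interior of a uniform manifold $P$.

**Theorem 3.1 (Uniformization of thickenings).** *There is an $r$ such that the following holds for every thickening $W$ of $\Sigma_r(\Gamma)$ and every sufficiently large $a$. Put $V=W\times I^a$ and $N=\dim V-1$. Then $\partial\Gamma$, with a suitable visual metric, is bi-Lipschitz to a set $\Lambda\subset\mathbb S^N$ of Hausdorff dimension less than $N-1$, and there is a homeomorphism*
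$$\Phi:\partial V\to\mathbb S^N\setminus\Lambda$$
*with the following properties.*

1. *For some $L$, the map $\Phi$ is locally $L$-bi-Lipschitz for the conformal metric $|dz|/\operatorname{dist}(z,\Lambda)$.*
2. *Suppose that points $z_i\in\partial V$ stay within a bounded distance of vertices $x_i$ of $\Gamma$, and let $\xi\in\partial\Gamma=\Lambda$. Then $\Phi(z_i)\to\xi$ if and only if $x_i\to\xi$.*
3. *Attach to $V$ the end $\partial V\times[0,\infty)$, with the metric $e^{2t}ds^2+dt^2$. The resulting space is bi-Lipschitz to $\mathbb H^{N+1}$, in such a way that the ray $z\times[0,\infty)$ lands at $\Phi(z)$ and $\Gamma$ is quasi-isometrically embedded.*

We first build an explicit Euclidean model $C$ of $\Gamma$. We then show that $C$ and $\Sigma$ have a common conical extension, and apply Section 2.

## 3.1. A Euclidean model

Visual metrics on $\partial\Gamma$ are doubling [BS, §9]. By Assouad's theorem [As], the square root of a doubling metric has a bi-Lipschitz embedding in some $\mathbb R^n$. So for some $\varepsilon\in(0,\log2)$ we may regard $\partial\Gamma$ as a set $\Lambda\subset[-1,1]^n$ with
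$$|\xi-\eta|\asymp e^{-\varepsilon(\xi|\eta)}.$$
Throughout this section, Euclidean spaces carry the maximum norm.

For $j\in\mathbb N$, let $h(j)$ be the power of $2$ such that $h(j)\le e^{-\varepsilon j}<2h(j)$. For a vertex $x$, put $h_x=h(|x|)$. Let $\xi_x$ be the endpoint of a ray passing within a bounded distance of $x$. Choose $y_x\in h_x\mathbb Z^n$ with $|y_x-\xi_x|\le h_x$, taking $y_o=0$.

By hyperbolicity, $(x|z)$ differs from $\min\{|x|,|z|,(\xi_x|\xi_z)\}$ by a bounded amount. Hence there is a $c_0\ge1$ such that
$$c_0^{-1}e^{-\varepsilon(x|z)}\le|y_x-y_z|+h_x+h_z\le c_0e^{-\varepsilon(x|z)}.\tag{3.1}$$
In particular, if $x$ lies on a geodesic from $o$ to a vertex $z$, or to a boundary point $\xi$, then respectively
$$|y_x-y_z|\le2c_0h_x,\qquad|y_x-\xi|\le2c_0h_x.\tag{3.2}$$
Fix an integer $A\ge4c_0$.

**Definition of $C$.** Triangulate the dyadic Whitney decomposition of $\mathbb R^n\setminus\Lambda$, using finitely many patterns up to scale. At each vertex, round the distance to $\Lambda$ to a power of $2$. Interpolate linearly, extend by zero on $\Lambda$, and multiply by a small constant. We obtain a function $\rho\asymp\operatorname{dist}(\cdot,\Lambda)$ with Lipschitz constant at most $1/(3A)$. Thus, for some $c_1$,
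$$3A\,\rho(y)\le\operatorname{dist}(y,\Lambda)\le c_1\rho(y),\tag{3.3}$$
and $\rho(y)\le1/2$ when $|y|\le A$. Set
$$C=\{(y,h)\in\mathbb R^n\times(0,2]:\ |y|\le A,\ h\ge\rho(y)\}.$$
This is a manifold with boundary. We call $h$ the *height*.

**Choice of constants.** Let $\delta_0$ be such that any four vertices satisfy
$$d(x_1,x_2)+d(x_3,x_4)\le\max\{d(x_1,x_3)+d(x_2,x_4),\ d(x_1,x_4)+d(x_2,x_3)\}+\delta_0.$$
Put $c_2=\varepsilon^{-1}\log(7Ac_0)$. Choose an integer $s\ge\max\{\delta_0,2c_2\}$ such that $h(j+s)\le h(j)/2$ for all $j$. Set $r=2s$ and $\Sigma=\Sigma_r(\Gamma)$. By (3.1), we may then choose an integer $R\ge\max\{2,c_1\}$ such that
$$|y_x-y_z|+h_x+h_z\le Rh_x\quad\text{whenever }d(x,z)\le r.\tag{3.4}$$

To each vertex $x$ of $\Gamma$ we attach the compact polyhedron
$$C_x=\{(y,h)\in C:\ |y-y_x|\le A(h+h_x),\ \ h_x/R\le h\le Rh_x\}.$$

Cut the upper half-space into dyadic Whitney boxes. Up to translation and scaling, the set $C$ and the sets $C_x$ form only finitely many configurations in a box. By the finiteness principle, $C$ has a triangulation in which every $C_x$ is a subcomplex of bounded size, the simplices have finitely many shapes, and the diameter of a simplex is comparable to the height of any of its points. With this triangulation $C$ is uniform, and its metric is locally bi-Lipschitz to $|dz|/h$, with a uniform constant.

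**Lemma 3.2.** *The complex $C$ is boundedly acyclic.*

**Proof:** Contract $C$ by moving points vertically up to the face $h=2$, and then contracting this face radially. For a simplex $\tau$, let $H\tau$ be the polyhedral chain that it sweeps out. Then $\partial H+H\partial=\mathrm{id}$ in positive degrees.

Let $u$ be a bounded cocycle of degree $i\ge2$. Its Whitney form $\omega$ is a closed piecewise smooth $i$-form, whose integral over each simplex is the value of $u$. Its Euclidean norm at height $t$ is $\lesssim t^{-i}$. Put $\beta(\tau)=\int_{H\tau}\omega$. By Stokes' theorem, $\delta\beta=u$.

If $\tau$ is an $(i-1)$-simplex whose lowest point has height $h$, then
$$|\beta(\tau)|\lesssim h^{i-1}\Big(1+\int_h^2t^{-i}\,dt\Big)\lesssim1.$$
The last inequality uses $i\ge2$. ∎

## 3.2. Comparison of $\Sigma$ and $C$

For a simplex $\sigma$ of $\Sigma$, put $C_\sigma=\bigcap_{x\in\sigma}C_x$. For a simplex $\tau$ of $C$, let $\Sigma_\tau$ be the full subcomplex of $\Sigma$ spanned by the vertices $x$ such that $\tau\subset C_x$. Thus $\tau\subset C_\sigma$ if and only if $\sigma\subset\Sigma_\tau$.

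**Lemma 3.3.** *Every $C_\sigma$ is contractible.*

**Proof:** Let $x$ be a vertex of $\sigma$ for which $h_x$ is smallest, and put $t=\min\{2,Rh_x\}$. By (3.4), $t\ge h_z$ for all $z\in\sigma$. Moving points vertically upwards deforms $C_\sigma$ onto its slice at height $t$. This slice is the part of the box
$$\{y:\ |y|\le A,\ \ |y-y_z|\le A(t+h_z)\text{ for all }z\in\sigma\}$$
on which $\rho\le t$.

The box contains $y_x$. This follows from (3.4) if $t=Rh_x$, and from $|y_z|\le2$ if $t=2$. Every point $y$ of the box satisfies
$$\operatorname{dist}(y,\Lambda)\le A(t+h_x)+h_x\le3At,$$
so $\rho(y)\le t$ by (3.3). The slice is therefore the whole box. ∎

**Lemma 3.4.** *Every $\Sigma_\tau$ is contractible, and these complexes have bounded size.*

**Proof:** Let $(y,h)$ be the barycenter of $\tau$. Since the sets $C_x$ are subcomplexes, the vertex set of $\Sigma_\tau$ is
$$S=\{x:\ |y-y_x|\le A(h+h_x),\ \ h/R\le h_x\le Rh\}.$$
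Let $\ell$ be the least level with $h(\ell)\le Rh$. All vertices of $S$ have level at least $\ell$.

*The set $S$ has a vertex $x_0$ of level $\ell$.* If $\ell=0$, take $x_0=o$. Otherwise $h(\ell)>Rh/2$. Let $\xi\in\Lambda$ be a point nearest to $y$, so that $|y-\xi|\le c_1h\le2h(\ell)$. Let $x_0$ be the vertex of level $\ell$ on a ray to $\xi$. By (3.2),
$$|y-y_{x_0}|\le(2+2c_0)h(\ell)\le Ah(\ell),$$
so $x_0\in S$.

In both cases $h\le2h(\ell)$. For $x\in S$ we get $|y_x-y_{x_0}|+h_x+h_{x_0}\le7Ah(\ell)$. Hence $(x|x_0)\ge\ell-c_2$ by (3.1), that is,
$$d(x,x_0)\le|x|-\ell+2c_2\le|x|-\ell+s.\tag{3.5}$$
The levels occurring in $S$ lie in an interval of bounded length. So $S$ has bounded size.

*Vertices of high level can be removed.* Let $x\in S$ have maximal level, and suppose that $|x|\ge\ell+s$. Let $x'$ be the vertex at distance $s$ from $x$ on a geodesic from $o$ to $x$. Then $h/R\le h_{x'}\le Rh$, and by (3.2)
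$$|y-y_{x'}|\le A(h+h_{x'}/2)+2c_0h_{x'}\le A(h+h_{x'}).$$
So $x'\in S$. If $z\in S$ and $d(x,z)\le2s$, the four-point inequality gives
$$d(x',z)+|x|\le\max\{s+|z|,\ |x'|+2s\}+\delta_0\le|x|+2s.$$
Thus the link of $x$ in $\Sigma_\tau$ is a cone with apex $x'$, and removing $x$ does not change the homotopy type.

We repeat this in order of decreasing level. The vertex $x'$ is always still present when $x$ is removed. At the end all levels are less than $\ell+s$. By (3.5), what remains is a cone with apex $x_0$. ∎

Let $Y$ be the complex obtained from the disjoint union of $\Sigma$ and $C$ by adding the join $\sigma*\tau$ whenever $\tau\subset C_\sigma$. It is uniform, and it contains $\Sigma$ and $C$ as full subcomplexes.

**Proposition 3.5 (A common conical extension).** *The complex $Y$ is a conical extension of both $\Sigma$ and $C$. In particular, $\Sigma$ is boundedly acyclic.*

**Proof:** Let $Z_1\supset\Sigma$ be a full subcomplex, and let $c\notin Z_1$ be a vertex. Then $c\in C$. The complex $\operatorname{lk}(c,Y)\cap Z_1$ is the union of $\Sigma_c$ and of the joins $\tau*\Sigma_{c*\tau}$, where $\tau$ runs over the simplices of $\operatorname{lk}(c,C)\cap Z_1$.

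Attach these joins to $\Sigma_c$ in order of increasing $\dim\tau$. Each is attached along $\partial\tau*\Sigma_{c*\tau}$. By Lemma 3.4, both the join and this subcomplex are contractible. So the union has the homotopy type of $\Sigma_c$, which is contractible.

The argument for $C$ is symmetric and uses Lemma 3.3. The last assertion follows from Proposition 2.2(1) and Lemma 3.2. ∎

**Proposition 3.6 (Stable uniqueness).** *Let $W$ be a thickening of $\Sigma$. For every sufficiently large $a$, there is a uniform homeomorphism $W\times I^a\to C\times I^b$, with $b\ge3$, which sends each vertex $x$ of $\Gamma$ within a bounded distance of $C_x\times I^b$.*

**Proof:** Put $P_1=W$ and $P_2=C\cup(\partial C\times[0,1])$. These manifolds contain $\Sigma$ and $C$ in their interiors, and there are uniform retractions $p_1:P_1\to\Sigma$ and $p_2:P_2\to C$. By Lemma 2.1 and its proof,
$$\mathcal N(\Sigma,P_1)\approx W,\qquad\mathcal N(C,P_2)\approx C.$$
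Propositions 2.2 and 3.5 give uniform retractions $r_1:Y\to\Sigma$ and $r_2:Y\to C$ which move points at most some distance $D$.

Color the vertices of $Y$ with $j$ colors, so that distinct vertices at distance at most $2D+2$ have distinct colors. Any large $j$ will do. Let $\kappa:Y\to\mathbb R^j$ be the map which is affine on simplices and sends a vertex to the basis vector of its color. Define
$$\iota=(r_1,r_2,\kappa):Y\to E=P_1\times P_2\times[-2,2]^j.$$
Two points with the same image under $r_1$ are at distance at most $2D$, and $\kappa$ separates such points. So $\iota$ is a uniform embedding in the interior of $E$.

Consider the two graphs
$$M_1=\{(z,\,r_2p_1z,\,\kappa p_1z):z\in P_1\},\qquad M_2=\{(r_1p_2z,\,z,\,\kappa p_2z):z\in P_2\}.$$
They are uniformly embedded copies of $P_1$ and $P_2$, which contain $\iota\Sigma$ and $\iota C$ respectively. Let $a$ and $b$ be their codimensions; both increase with $j$. Subdivide $E$ uniformly so that $M_1$, $M_2$ and the images of all subcomplexes of $Y$ are full. For large $j$ we obtain uniform homeomorphisms
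$$W\times I^a\cong\mathcal N(\iota\Sigma,E)\approx\mathcal N(\iota Y,E)\approx\mathcal N(\iota C,E)\cong C\times I^b.$$
The outer two come from Proposition 2.4 and Lemma 2.1(1). The inner two come from Proposition 2.2(2).

The outer maps are at bounded distance from $\iota$ on $\Sigma$ and on $C$. The inner ones move points a bounded distance. Since $x$ is adjacent in $Y$ to the vertices of $C_x$, the last assertion follows. ∎

## 3.3. Proof of Theorem 3.1

Put $N=n+b$. The map $(y,h,v)\mapsto(y,hv,h)$ sends $C\times I^b$ onto
$$V'=\{(y,w,h)\in\mathbb R^n\times\mathbb R^b\times(0,2]:\ |y|\le A,\ \ h\ge\max\{\rho(y),|w|\}\}.$$
It is locally bi-Lipschitz, with a uniform constant, for the metric $|dz|/h$ on $V'$. By Proposition 3.6, we may thus identify $V$ with $V'$. The closure of $V'$ is $\overline{V'}=V'\cup\Lambda$, where $\Lambda$ stands for $\Lambda\times0\times0$. By (3.3), $\operatorname{dist}(z,\Lambda)\asymp h$ on $V'$. Points of $V$ near a vertex $x$ correspond to points with
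$$h\asymp h_x,\qquad|y-y_x|\lesssim h_x.\tag{3.6}$$

**The sphere.** We claim that $\overline{V'}$ is star-shaped with respect to every point $(y_1,w_1,h_1)$ near $p=(0,0,3/2)$. The conditions $|y|\le A$ and $|w|\le h\le2$ are convex, and they hold strictly at $p$. For the remaining condition, let $(y,w,h)\in\overline{V'}$ and $0\le t\le1$. Then
$$(1-t)h+th_1\ge\rho(y)+t\big(h_1-\tfrac12\big)\ge\rho(y)+\frac{t|y-y_1|}{3A}\ge\rho\big((1-t)y+ty_1\big).$$
This proves the claim.

A compact set which is star-shaped with respect to a ball has a Lipschitz radial function. So radial projection from $p$ is a bi-Lipschitz homeomorphism from the frontier $\partial V'\cup\Lambda$ of $\overline{V'}$ onto $\mathbb S^N$. Let $\Phi$ be its restriction to $\partial V'$, and denote the image of $\Lambda$ again by $\Lambda$. This set has dimension at most $n<N-1$. Property (1) follows from $\operatorname{dist}(z,\Lambda)\asymp h$, and property (2) from (3.1) and (3.6).

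**Hyperbolic space.** Let $B=[-2A,2A]^n\times[-3,3]^b\times[0,3]$. The box $B$ is radially bi-Lipschitz to a round ball centered at $p$. So its interior, with the metric $|dz|/\operatorname{dist}(z,\partial B)$, is bi-Lipschitz to $\mathbb H^{N+1}$. It contains $V'$, and $\operatorname{dist}(z,\partial B)\asymp h$ on $V'$.

Describe a point of $B\setminus V'$ by its direction $\theta\in\mathbb S^N$ from $p$ and by its radial distance $u$ to $\partial B$. In these coordinates the metric is comparable to $(d\theta^2+du^2)/u^2$. The set $\partial V'$ is a graph $u=\varphi(\theta)$ over $\mathbb S^N\setminus\Lambda$, where $\varphi$ is Lipschitz and $\varphi\asymp\operatorname{dist}(\cdot,\Lambda)$. Substituting $u=e^{-t}\varphi(\theta)$, with $t\ge0$, we get
$$e^{2t}\frac{d\theta^2}{\varphi^2}+\Big(dt-\frac{d\varphi}{\varphi}\Big)^2\asymp e^{2t}\frac{d\theta^2}{\varphi^2}+dt^2.$$
By (1), this is comparable to the metric of the end in (3).

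Finally, take two points $z,z'\in V'$ of heights $h,h'$. Up to multiplicative and additive constants, their distance in $B$ is
$$\log\frac{(|z-z'|+h+h')^2}{hh'}.$$
If they lie near vertices $x,x'$, then by (3.1) and (3.6) this differs from $\varepsilon\,d(x,x')$ by a bounded amount. So $\Gamma$ is quasi-isometrically embedded. ∎

# 4. Groups and maps

It remains to find thickenings on which the dynamics acts. The following observation then gives the bound on dilatation.

**Lemma 4.1.** *In the situation of Theorem 3.1, there is a constant $K$ with the following property. Let $g$ be a continuous map from an open subset of $\mathbb S^N$ to $\mathbb S^N$, with bounded multiplicity. Suppose that off $\Lambda$ it has the form $\Phi\circ F\circ\Phi^{-1}$, where $F$ is an orientation-preserving local isometry of $\partial V$. Then $g$ is $K$-quasiregular.*

**Proof:** Off $\Lambda$, the map $g$ is locally $L^2$-bi-Lipschitz for a conformal metric. So it is $K$-quasiregular there, with $K=L^{4N}$. Its Jacobian is integrable because its multiplicity is bounded. Hence $\|Dg\|^N$ is integrable. Since $\dim\Lambda<N-1$, almost every coordinate line in a chart misses $\Lambda$. Therefore $g$ is absolutely continuous on lines and belongs to $W^{1,N}_{\rm loc}$. ∎

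## 4.1. Hyperbolic groups

**Proposition 4.2 (Invariant thickenings).** *Let a discrete group $G$ act simplicially, properly and cocompactly on a connected uniform complex $\Sigma$. Then $\Sigma$ has a thickening $W$ on which $G$ acts simplicially, faithfully, properly and cocompactly, extending the action on the vertices of $\Sigma$.*

If $G$ is torsion-free, this is immediate: take a regular neighborhood of the compact polyhedron $\Sigma/G$ in a Euclidean space, and pass to the corresponding covering. The general case requires an equivariant vector bundle, as in Pardon's thickening of orbispaces [P]. We use the following three results.

- (Lück and Oliver [LO, §2].) A finite-dimensional proper $G$-complex whose stabilizers have bounded order carries a complex $G$-vector bundle whose fiber at each point is a nonzero multiple of the regular representation of the stabilizer.
- (Jaworowski [J].) Let $Z$ be a compact invariant set in a finite-dimensional representation of a compact Lie group. If the fixed set in $Z$ of every closed subgroup is a Euclidean neighborhood retract, then $Z$ is an equivariant neighborhood retract.
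- (Shiota and Yokoi [SY].) Subanalytically homeomorphic compact polyhedra are PL homeomorphic. In particular, a subanalytic triangulation of an analytic manifold is a PL manifold.

**Proof:** *A frame bundle.* Take the bundle of Lück and Oliver, of rank $k$ say. Using a partition of unity, embed it equivariantly in $\Sigma\times\mathcal H$, where $\mathcal H$ is a unitary representation of $G$. Subdivide $\Sigma$ finely and equivariantly. Let $\Pi_v$ be the orthogonal projection onto the fiber at a vertex $v$. At the point $x=\sum t_vv$, replace the fiber by the spectral subspace $E_x$ of $\sum t_v\Pi_v$ for its $k$ eigenvalues near $1$. This gives an isomorphic bundle, which is semialgebraic over each simplex.

Let $\mathrm{Fr}$ be its bundle of unitary frames, and put $U=U(k)$. Stabilizers act faithfully on the fibers. So $G$ acts freely on $\mathrm{Fr}$, and this action commutes with the free action of $U$.

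*An embedding of the quotient.* Let $v$ be a vertex, with stabilizer $G_v$. The part of $\mathrm{Fr}$ over the closed star of $v$ is a compact semialgebraic invariant set in a finite-dimensional representation of $G_v\times U$. The $G_v$-invariant real polynomials of degree at most $\#G_v$ on this representation separate $G_v$-orbits, and they form a finite-dimensional $U$-module. Evaluating them gives a $U$-equivariant polynomial map $j_v$ whose fibers are the $G_v$-orbits.

The open stars of distinct vertices in the orbit of $v$ are disjoint. So the map $(t_v,t_vj_v)$ extends to $\mathrm{Fr}$, by $G$-invariance over these stars and by zero elsewhere. Take the product of these maps over representatives of the orbits of vertices. We obtain a $U$-equivariant embedding of $\mathrm{Fr}/G$ in a representation $\mathcal V$ of $U$, which is semialgebraic over each simplex. After adding to $\mathcal V$ the space of $k\times k$ matrices, we may assume that free orbits are dense in $\mathcal V$.

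*An analytic manifold.* Compact semialgebraic sets are polyhedra. So by Jaworowski's theorem there is an equivariant retraction of an invariant open set $O\subset\mathcal V$ onto $\mathrm{Fr}/G$. Pull back the covering $\mathrm{Fr}\to\mathrm{Fr}/G$ to a covering $\widetilde O\to O$. The group $U$ acts freely on $\widetilde O$, because $\widetilde O$ maps equivariantly to $\mathrm{Fr}$.

Hence $P_0=\widetilde O/U$ is an analytic manifold, with charts given by normal slices to the orbits in $\mathcal V$. It contains $\Sigma=\mathrm{Fr}/U$. The group $G$ acts properly on $P_0$, freely on a dense subset, and $P_0/G=O/U$.

*A triangulation.* The orbit space $\mathcal V/U$ is semialgebraic. Triangulate semialgebraically a compact neighborhood of $\Sigma/G$ in $O/U$, compatibly with the orbit types and with the images of the simplices of $\Sigma$. Over each open simplex the projection $P_0\to P_0/G$ is a covering. Each lift of an open simplex extends continuously to the closed simplex, since the projection is locally the quotient by a finite group. After barycentric subdivision, the lifts form an invariant triangulation of a neighborhood of $\Sigma$ in $P_0$. It has finitely many orbits of simplices, and it is semialgebraic in the charts.

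By the theorem of Shiota and Yokoi, this triangulation is a PL manifold near $\Sigma$, and each simplex of $\Sigma$ is a subcomplex which is a PL ball. Working cell by cell, we get a uniform homeomorphism from $\Sigma$ with its old PL structure to $\Sigma$ with the new one, which preserves each simplex. Let $P$ be the second derived neighborhood of $\Sigma$, and put $W=\mathcal N(\Sigma,P)$. ∎

**Proof of Theorem 1.1:** Let $\Gamma$ be a Cayley graph of $G$. It satisfies the assumptions of Section 3, and $G$ acts properly and cocompactly on its Rips complex $\Sigma$. Take $W$ from Proposition 4.2, and put $V=W\times I^a$ with $a$ large.

The manifold $W$ is contractible, hence orientable. Let an element of $G$ act on $I^a$ trivially if it preserves the orientation of $W$, and by reflection of the last coordinate otherwise. Then $G$ acts on $V$ and on $\partial V$ by orientation-preserving isometries. Both actions are faithful, properly discontinuous and cocompact.

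Transport the action on $\partial V$ to $\mathbb S^N\setminus\Lambda$ by $\Phi$, and let $G$ act on $\Lambda$ as it does on $\partial G$. By Theorem 3.1(2), this is an action on $\mathbb S^N$ by homeomorphisms, and every orbit in $\mathbb S^N\setminus\Lambda$ accumulates exactly on $\Lambda$. By Lemma 4.1 it is uniformly quasiconformal. This proves (1) and (2).

The group also acts isometrically and properly on $V\cup(\partial V\times[0,\infty))$, preserving the coordinate $t$. By Theorem 3.1(3), this gives a uniformly bi-Lipschitz action on $\mathbb H^{N+1}$ with quasi-isometrically embedded orbits. Its continuous extension to the sphere agrees with the previous action on the dense set $\mathbb S^N\setminus\Lambda$, hence everywhere. This proves (3). ∎

## 4.2. Unramified cxc systems

Let $f:\mathfrak X_1\to\mathfrak X_0$ be as in Theorem 1.3. We recall what we need from [HP].

The repellor $X$ is totally invariant. It has a finite cover $\mathcal U_0$ by connected open sets, and $\mathcal U_n$ denotes the set of components of their preimages under $f^n$. Axiom [Expansion] says that the mesh of $\mathcal U_n$ tends to zero.

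The graph $\Gamma=\Gamma(f,\mathcal U_0)$ has a base vertex of level $0$, and the elements of $\mathcal U_{n-1}$ are its vertices of level $n$. Two vertices are joined if their levels differ by at most one and they have a point of $X$ in common. The map $f$ induces a map $F$ of $\Gamma$ which lowers positive levels by one. By [HP, Theorems 3.2.1 and 3.3.1], $\Gamma$ is hyperbolic and quasi-starlike, $F$ extends continuously to $\partial\Gamma$, and $F|\partial\Gamma$ is conjugate to $f|X$. The canonical gauge of $f$ is that of the visual metrics.

**Lemma 4.3.** *Given $k\ge1$, if $|x|$ is large enough, then $x$ has exactly $d$ preimages under $F$, and $F$ maps the ball $B(x,k)$ isomorphically onto $B(Fx,k)$. In particular, $\Gamma$ has bounded valence.*

**Proof:** Cover $X$ by finitely many open sets which are evenly covered by $f$. By Axiom [Expansion], the vertices of a ball of radius $k$ at a high level are all contained, as sets, in a single one of them. Each such vertex has exactly one preimage in each of the $d$ sheets. By total invariance, two of these preimages meet in $X$ if and only if they lie in the same sheet and their images meet in $X$. This proves the first assertion. It follows that $F$ preserves valence above some level, and there are only finitely many vertices below that level. ∎

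So Theorem 3.1 applies to $\Gamma$. Extend the level function affinely to $\Sigma$. By the lemma, at high levels $F$ defines a $d$-to-one simplicial map of $\Sigma$, which sends closed stars isomorphically onto closed stars and satisfies $|Fz|=|z|-1$.

**Proposition 4.4 (Invariant thickenings).** *The complex $\Sigma$ has a thickening $W$ such that $F$ extends, outside a compact subset of $W$, to an orientation-preserving simplicial local homeomorphism which commutes with the canonical retraction.*

**Proof:** Pass to an iterated barycentric subdivision of $\Sigma$ in which the level varies by less than $1$ on each closed star. Choose $\ell$ so that $F$ is an isomorphism on the closed star of each vertex of level at least $\ell-1$. Define the *color* of a vertex $v$ to be the first of the vertices $v,Fv,F^2v,\dots$ whose level is less than $\ell$. There are finitely many colors, and $F$ preserves colors at levels at least $\ell$.

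Two vertices of the same color in one closed star coincide. Indeed, their levels differ by an integer, so they are equal. The two vertices are therefore identified by some iterate of $F$, and this iterate is injective on the star.

Let $S$ be the boundary of a simplex whose vertices are the colors and one further point. The coloring defines a simplicial map $\pi:\Sigma\to S$ which is injective on closed stars. It satisfies $\pi\circ F=\pi$ at high levels.

For each simplex $\sigma$ of $\Sigma$, let $H_\sigma$ be a copy of the closed star of the barycenter of $\pi\sigma$ in the second barycentric subdivision of $S$. Whenever $\sigma$ is a face of $\sigma'$, glue $H_\sigma$ to $H_{\sigma'}$ along their common part in $S$. Call the result $P$. If $v$ is a vertex of $\sigma$, then near $H_\sigma$ the complex $P$ is a copy of part of the second derived neighborhood of $\pi(\operatorname{star}v)$ in $S$. So $P$ is a uniform manifold, immersed in $S$ with codimension zero, and it contains a subdivision of $\Sigma$ as a full subcomplex of its interior.

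At high levels, the tautological maps $H_\sigma\to H_{F\sigma}$ fit together into a simplicial local homeomorphism. It commutes with the immersion in $S$, so it preserves orientation. Take $W=\mathcal N(\Sigma,P)$. ∎

**Proof of Theorem 1.3:** Take $W$ from Proposition 4.4 and put $V=W\times I^a$. Let $F$ act trivially on $I^a$. Extend the level function to $V$ through the canonical retraction onto $\Sigma$. It is a proper PL function, and $|Fz|=|z|-1$ wherever $F$ is defined. For a large $\ell$ and for $k\ge0$, put
$$\mathfrak Y_k=\Lambda\cup\Phi\big(\{z\in\partial V:|z|>\ell+k\}\big).$$
These sets are open, $\mathfrak Y_{k+1}\Subset\mathfrak Y_k$, and $\bigcap_k\mathfrak Y_k=\Lambda$.

Define $g:\mathfrak Y_1\to\mathfrak Y_0$ by $g=\Phi\circ F\circ\Phi^{-1}$ off $\Lambda$, and by $g=F|\partial\Gamma$ on $\Lambda$. By Theorem 3.1(2), $g$ is continuous. It is proper, and every point of $\mathfrak Y_0$ has exactly $d$ preimages. The domain of $g^k$ is $\mathfrak Y_k$. So the nonescaping set is $\Lambda$, and (2) holds by construction.

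Each iterate $F^k$ is an orientation-preserving local isometry of $\partial V$, of multiplicity $d^k$. By Lemma 4.1, $g^k$ is $K$-quasiregular with $K$ independent of $k$. This proves (1). In particular $g$ is open. Since all its fibers have the same finite cardinality, it is a covering. ∎
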